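\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\G}{\mathcal G}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\bb}{\mathbf b}
\newcommand{\yy}{\mathbf y}
\newcommand{\dv}{\operatorname{div}}
\allowdisplaybreaks

\begin{document}

\title[A random small aspect ratio limit]{A random solution of the primitive equations as the small aspect ratio limit of the Navier-Stokes equations: the hydrostatic approximation below $L^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
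The hydrostatic approximation replaces the Navier-Stokes equations in a thin layer by the primitive equations. Weak solutions of the primitive equations were recently shown to be non-unique, and one may hope that the small aspect ratio limit selects one of them. We prove that it does not. For a set of initial data which is dense in $L^p\cap H^r$, for any $p<4$ and $r<1/2$, the unforced scaled Navier-Stokes equations have a unique global solution for every small aspect ratio, smooth for positive times, and yet these solutions have no limit, even as distributions. We determine all their limit points, which form a Knaster continuum of Leray-Hopf solutions of the primitive equations. We then show that the limit does exist in law. If the aspect ratio has any relative uncertainty with a density, the Navier-Stokes solutions converge to a random solution of the primitive equations, whose law has no atoms and does not depend on that density.
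\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

The ocean and the atmosphere are much wider than they are deep. Models of their large-scale motion exploit this by replacing the vertical momentum equation with the hydrostatic balance, which turns the Navier-Stokes equations into the primitive equations. This presupposes that the flow becomes independent of the aspect ratio once that ratio is small. We show that this fails for a dense set of finite energy data, and that for these data it is the statistics of the flow that become independent of the aspect ratio.

Consider a layer with aspect ratio $\e$, horizontal viscosity $1$ and vertical viscosity $\e^2$. After the vertical variable and velocity are stretched as in \cite{AZGU,LT}, the velocity $u=(v,w)$, $v=(v_1,v_2)$, solves the scaled Navier-Stokes equations
\begin{equation}\label{SNS}
(SNS)\quad\left\{\begin{array}{l}
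\partial_tv+u\cdot\nabla v-\Delta v+\nabla_Hp=0,\\
\dv_Hv+\partial_zw=0,\\
\e^2(\partial_tw+u\cdot\nabla w-\Delta w)+\partial_zp=0.
\end{array}\right.
\end{equation}
The primitive equations (PEs) are the case $\e=0$. We work on $\Omega=(\mathbb R/2\pi\mathbb Z)^3$, with coordinates $(x,z)=(x_1,x_2,z)$; the subscript $H$ refers to $x$. We always take $v$ even and $w$ odd in $z$, which corresponds to impermeable stress-free walls. An initial datum $u_0=(v_0,w_0)\in L^2$ is called \emph{admissible} if it has this symmetry, is divergence free, and has mean zero.

\begin{definition}
Let $\e\geq0$ and $U=(v,\e w)$. A distributional solution of \eqref{SNS} is a Leray-Hopf solution with datum $u_0$ if $U\in C_w([0,\infty);L^2)\cap L^2(0,\infty;H^1)$, $U(0)=(v_0,\e w_0)$, and
$$
\|U(t)\|_{L^2}^2+2\int_0^t\|\nabla U\|_{L^2}^2\,dt'\leq\|U(0)\|_{L^2}^2\quad\mbox{for all }t\geq0.
$$
\end{definition}

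Weak solutions of (PEs) were constructed by Lions--Temam--Wang \cite{LTW}, and global strong solutions by Cao--Titi \cite{CT}. Az\'erad--Guill\'en \cite{AZGU} proved that, for finite energy data, solutions of (SNS) converge weakly to weak solutions of (PEs) along subsequences. For $v_0\in H^1$, Li--Titi \cite{LT} proved that the whole family converges strongly, uniformly in time, at the rate $O(\e)$. See Furukawa et al.\ \cite{FGHHKW} for convergence in maximal regularity norms, and Li--Titi--Yuan \cite{LTY} for weaker vertical viscosity. The results on convergence of the whole family compare (SNS) with a unique solution of (PEs). Such uniqueness holds for all $L^2$ data in two dimensions, by Li--Liu--Titi--Wang \cite{LLTW2D}, but it fails in three dimensions. This was shown by Liao--Tan \cite{LIAOTAN} for data in $L^3$, and by Li--Liu--Titi--Wang \cite{LLTW} for data in $L^p\cap H^r$, $p<4$, $r<1/2$.

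These examples leave the status of the hydrostatic approximation open. For $p>3$, the system (SNS) is locally well-posed in $L^p$. Its solution might converge as $\e\to0$, and so single out the physical solution of (PEs). Our first theorem rules this out. To state it, let
$$
K=\big\{\bb=(b_n)_n\in[-1,1]^{\mathbb N}:\ b_n=1-2b_{n+1}^2\mbox{ for all }n\big\},
$$
with the product topology. This compact connected space is the Knaster continuum. Let $\mathcal X$ be the space of continuous maps $[0,\infty)\to L^2(\Omega)$ that vanish at infinity, with the supremum norm.

\begin{theorem}\label{thm1}
Let $2\leq p<4$, $0\leq r<1/2$, $\delta>0$, and let $u^*$ be any smooth admissible datum. There are an admissible datum $u_0$, with
$$
\|u_0-u^*\|_{L^p}+\|u_0-u^*\|_{H^r}<\delta,
$$
and a number $\e_0>0$, such that the following hold.

(i) For $0<\e<\e_0$, (SNS) has exactly one Leray-Hopf solution $(v_\e,w_\e)$ with datum $u_0$, and it is smooth for $t>0$. The family $(v_\e)$ is relatively compact in $\mathcal X$.

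(ii) There is a continuous injective map $\bb\mapsto v^{\bb}$ from $K$ to $\mathcal X$ whose image is exactly the set of limit points of $v_\e$ as $\e\to0$. Each $v^{\bb}$ is a Leray-Hopf solution of (PEs) with datum $u_0$, is smooth for $t>0$, and satisfies the energy equality.

In particular, $v_\e$ does not converge as $\e\to0$, even in the sense of distributions.
\end{theorem}

The second theorem says what replaces the deterministic limit. The map $b\mapsto1-2b^2$ preserves the arcsine law $db/(\pi\sqrt{1-b^2})$. Hence there is a unique probability measure $\mathfrak m$ on $K$ under which every $b_n$ has this law.

\begin{theorem}\label{thm2}
Let $u_0$ be the datum constructed for Theorem \ref{thm1}, and let $\zeta$ be any random variable in $(0,1)$ with a density. Then, for every bounded continuous $\Lambda:\mathcal X\to\mathbb R$,
$$
\lim_{\e\to0}\mathbb E\,\Lambda(v_{\e\zeta})=\int_K\Lambda(v^{\bb})\,\mathfrak m(d\bb).
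$$
Thus $v_{\e\zeta}$ converges in law to a random solution of (PEs) with the deterministic datum $u_0$. The limit law has no atoms and does not depend on the law of $\zeta$.
\end{theorem}

\begin{remark}
(i) The datum does not depend on $\e$, and the equations contain neither force nor noise. In Theorem \ref{thm2} no subsequence is taken, and $\zeta$ may be confined to an arbitrarily short fixed interval.

(ii) Uniqueness of Leray-Hopf solutions of (PEs) for $v_0\in L^4$, and for $v_0\in H^{1/2}$, is announced in \cite[Section 1.3.3]{LLTW}, with the proof deferred to a companion paper. Given that result, the ranges $p<4$ and $r<1/2$ are optimal. We do not use it.

(iii) The data are dense, but they are specially constructed. We do not claim that a limit law exists for every finite energy datum.
\end{remark}

The proofs use the interaction behind \cite{LIAOTAN,LLTW}. A vertical velocity shifts the phase of a wave with vertical frequency $\la$ and amplitude about $\la^{1/2}$, and the resulting change of the stress generates a new vertical velocity. Passing a signal between scales by two waves with the same vertical frequency appears in \cite{LIAOTAN}, and horizontally concentrated waves that fill the depth appear in \cite{LLTW}. In those works, one prescribes the size of the perturbation at a large scale and solves for a solution of (PEs) that realizes it. We have no such freedom, because the solution of (SNS) is unique. We must follow it through a number of unstable stages that tends to infinity as $\e\to0$, and across the scale at which the flow ceases to be hydrostatic.

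To do so, we arrange the waves at lacunary frequencies $\la_n$ so that each stage amplifies its input, squares it, and adds a constant. The normalized amplitudes of the vertical velocity then obey
\begin{equation}\label{rec}
b_n\approx g_n(\e)-2b_{n+1}^2 .
\end{equation}
The constant $g_n(\e)$ is close to $1$ if $\e\la_{n+1}\ll1$, and the non-hydrostatic pressure suppresses it if $\e\la_n\gg1$. Thus $\e$ sets the starting point of a long orbit of the map $b\mapsto1-2b^2$. This orbit stays in $[-1,1]$, which gives estimates uniform in $\e$. It is also chaotic, which gives the limit law. The amplifier has a large gain, and the estimates close because it reads only functions even in $x_1$ and produces only functions odd in $x_1$, so that its square is zero.

Two further ideas are borrowed. Lacunary data that drive an inverse cascade were used by Bourgain--Pavlovi\'c \cite{BP} and Coiculescu--Palasek \cite{CP}. That chaotic dynamics across scales can give a universal random limit, in the spirit of Lorenz \cite{LORENZ}, was proved for singular ordinary differential equations by Drivas--Mailybaev--Raibekas \cite{DMR}, and for lattice models by Mailybaev--Raibekas \cite{MR}. For a failure of selection in another singular limit, see Colombo--Crippa--Sorella \cite{CCS}.

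Section \ref{sec2} contains the function spaces and the profiles of the waves. In section \ref{sec3} we define the datum and compute the wave interactions, and in section \ref{sec4} we solve \eqref{SNS} uniformly in $\e$. Theorems \ref{thm1} and \ref{thm2} are proved in sections \ref{sec5} and \ref{sec6}.

\section{Preliminaries}\label{sec2}

We use the following known results, rescaled to our periods.

\begin{lemma}[see \cite{CT} and {\cite[Theorem 1.2, Corollary 3.1]{LT}}]\label{known}
Consider an admissible datum with horizontal part $v_0$.

(i) If $\|v_0\|_{H^1}\leq B$, then (PEs) has a unique global strong solution. It is smooth for $t>0$, and the norm of $v$ in $L^\infty(0,\infty;H^1)\cap L^2(0,\infty;H^2)$ is at most $C(B)$.

(ii) If $\|v_0\|_{H^2}\leq B$ and $0<\e<\e_0(B)$, the same holds for (SNS), with $(v,\e w)$ in place of $v$.
\end{lemma}

Fix $T\in(0,1]$. We write $\hat f(t,\xi)$, $\xi=(k,j)\in\mathbb Z^2\times\mathbb Z$, for Fourier coefficients. For $\sigma\in\mathbb R$, let $X^\sigma$ and $Y^\sigma$ be the Banach spaces of functions on $(0,T]\times\Omega$, with coefficients continuous in $t$, given by the norms
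$$
\|f\|_\sigma=\sum_\xi\sup_{0<t\leq T}t^{\sigma/2}|\hat f(t,\xi)|,\qquad\|f\|^*_\sigma=\|(1+|\partial_z|)^{1/4}f\|_\sigma .
$$
These norms are nonincreasing and, by the H\"older inequality, log-convex in $\sigma$. For a function of $z$ alone we put $\|y\|=\sum_j|\hat y(j)|$. Let $\I$ and $M_\e$ be the multipliers with symbols $1/(ij)$ and $j^2/(j^2+\e^2|k|^2)$, both set equal to zero at $j=0$. Define
$$
\G f=\int_0^te^{(t-t')\Delta}f\,dt',\qquad\G_mf=\int_0^te^{(t-t')(\Delta_H-m^2)}f\,dt',\qquad\K=\partial_1^2\G_0\I .
$$

\begin{lemma}\label{heat}
Let $\sigma<2$, $0\leq\kappa\leq2$ and $m\in\mathbb Z\setminus\{0\}$. With $C$ independent of $T$ and $m$, we have:

(i) $\|fg\|_{\sigma+\sigma'}\leq\|f\|_\sigma\|g\|_{\sigma'}$, and likewise for the starred norms.

(ii) $|\nabla|^\kappa\G$, $|\nabla_H|^\kappa\G_0$ and $|m|^\kappa\G_m$ map $X^\sigma$ to $X^{\sigma+\kappa-2}$, and $Y^\sigma$ to $Y^{\sigma+\kappa-2}$, with norm at most $C$. Moreover, $\|\K f\|_\sigma^*\leq C\|f\|_\sigma$.

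(iii) $\|\G\partial_z(e^{imz}f)-ime^{imz}\G_mf\|_{\sigma-5/4}\leq C\|f\|_\sigma^*$.

(iv) $\|\K(e^{imz}f)\|^*_\sigma\leq C|m|^{-1/4}\|f\|_\sigma^*$.

(v) $\|\partial_1^2\G\I f-\K f\|^*_{\sigma-3/4}\leq C\|f\|_\sigma$.
\end{lemma}

\begin{proof}
Part (i) is the Young inequality. Part (ii) follows from
$$
\int_0^ta^\kappa e^{-(t-t')a^2}t'^{-\sigma/2}dt'\leq Ct^{1-(\kappa+\sigma)/2},\qquad a\geq0,
$$
which is seen by splitting the integral at $t/2$. For (iii), the function $a\mapsto ae^{-\tau a^2}$ is $1$-Lipschitz and bounded by $\tau^{-1/2}$, so its values at $m+j$ and $m$ differ by at most $C|j|^{1/4}\tau^{-3/8}$. We integrate this with $\tau=t-t'$. Part (iv) follows from (ii) and $|m|\leq(1+|j|)(1+|j+m|)$. For (v), we integrate $k_1^2e^{-\tau|k|^2}|j|^{-3/4}(1-e^{-\tau j^2})\leq\tau^{-5/8}$.
\end{proof}

A \emph{profile} is a continuous map $f$ from $[0,\infty)$ to the Schwartz space $\mathcal S(\mathbb R^2)$ whose seminorms grow at most polynomially in $t$. It is \emph{decaying} if they decay exponentially. For $S\in\mathcal S(\mathbb R^2)$ we write $\tilde S=e^{t\Delta_H}S$, and $\iint$ denotes the integral over $(0,\infty)\times\mathbb R^2$. Put
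$$
[f]_\la(t,x)=\sum_{l\in\mathbb Z^2}f\big(\la^2t,\la(x+2\pi l)\big),\quad\mbox{so that}\quad\G_{m\la}[f]_\la=\la^{-2}[\G_mf]_\la .
$$
The symbol $O(\la^{-\infty})$ means $O(\la^{-N})$ for every $N$, with constants that may depend on $T$.

\begin{lemma}\label{per}
Let $f$ be a decaying profile, $g$ a profile, and $0\leq\sigma<2$. Then
\begin{gather*}
\|[f]_\la\|_\sigma+\|[\partial_1^2\G_0f]_\la\|_\sigma\leq C\la^{-\sigma},\qquad\|[f]_\la[g]_\la-[fg]_\la\|_0=O(\la^{-\infty}),\\
\la^4\int_0^T\!\!\int_{\mathbb T^2}[f]_\la[g]_\la\,dxdt=\iint fg+O(\la^{-\infty}).
\end{gather*}
\end{lemma}

\begin{proof}
The coefficients of $[f]_\la$ are $(2\pi\la)^{-2}\hat f(\la^2t,k/\la)$, where $\hat f$ is the Fourier transform in $x$. With Lemma \ref{heat}(ii), this gives the first bound. Next, $[f]_\la[g]_\la-[fg]_\la=[h]_\la$, where $h=\sum_{l\neq0}f\,g(t,\cdot+2\pi\la l)$ has seminorms $O(\la^{-\infty})e^{-ct}$. This gives the other two statements.
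\end{proof}

We now choose the profiles of the waves. Let $\Gamma(t,x)$ be the heat kernel on $\mathbb R^2$. Fix a real $Q\in C_c^\infty(\{1<|x|<2\})$, $Q\neq0$, odd in $x_1$ and even in $x_2$, and set
$$
f_Q=e^{-2t}\Gamma\tilde Q,\qquad\omega=\partial_1^2\G_0f_Q .
$$
We have $|x|^2+|x-x'|^2\geq c(1+|x|^2)$ for $|x'|\geq1$. Hence $f_Q$ is a decaying profile, and its seminorms vanish to infinite order at $t=0$. The profile $\omega$ is nonzero, odd in $x_1$ and even in $x_2$.

\begin{lemma}\label{profiles}
There are real $S,P,\psi,D\in\mathcal S(\mathbb R^2)$ with the following properties.

(i) $S$ and $P$ are radial, and $\hat P\in C_c^\infty(\mathbb R^2\setminus\{0\})$. If
$$
a_0=e^{-9t}\tilde S,\quad a_i=3\G_3(\omega a_{i-1}),\quad\Sigma=\tfrac12a_1^2-a_0a_2,\quad F=\partial_1^2\G_0\Sigma,
$$
then $F$ is even in $x_2$ and $\iint\tilde PF=1$.

(ii) $D$ and $E=\partial_1^2\G_0(e^{-50t}\tilde\psi\tilde D)$ are even in $x_1$ and odd in $x_2$, with spectra in the annulus $\frac65\leq|k|\leq\frac53$. There is a probability measure $\mathfrak p$ on this annulus such that
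$$
\iint\tilde D\,(1-\kappa^2\Delta_H)^{-1}E=g(\kappa):=\int\frac{\mathfrak p(dk)}{1+\kappa^2|k|^2},\qquad\kappa\geq0 .
$$
\end{lemma}

\begin{proof}
For any decaying profile $f$, and any real $P$ with $\hat P\in C_c^\infty(\mathbb R^2\setminus\{0\})$, the Plancherel theorem gives
\begin{equation}\label{planch}
\iint\tilde P\,\partial_1^2\G_0f=-\frac1{8\pi^2}\int\overline{\hat P(k)}\,\frac{k_1^2}{|k|^2}\int_0^\infty e^{-t|k|^2}\hat f(t,k)\,dtdk .
\end{equation}

(i) Take $S=e^{-|x|^2/L}$ and put $\Theta=\G_0\omega$. We have $0\leq\tilde S\leq1$, and $\tilde S\to1$ as $L\to\infty$. By dominated convergence and the energy identity for $\Theta$,
\begin{align*}
\iint\Sigma&\to9\int_0^\infty e^{-18t}\Big(\frac12\|\Theta(t)\|_{L^2}^2-\int_0^t\!\!\int\omega\Theta\,dxdt'\Big)dt\\
&=-9\int_0^\infty e^{-18t}\int_0^t\|\nabla\Theta\|_{L^2}^2\,dt'dt<0 .
\end{align*}
Fix $L$ such that $\iint\Sigma<0$. For $f=\Sigma$, the inner integral in \eqref{planch} tends to $\iint\Sigma$ as $k\to0$. So we can take $\hat P\geq0$ radial, supported in a small annulus, and normalize it.

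(ii) Let $\phi\neq0$ be radial, with $0\leq\hat\phi\in C_c^\infty(\{|k|<\frac1{10}\})$. Take $D=\phi\cos x_1\sin x_2$ and $\psi=-c\phi$, $c>0$. The spectra of $D$ and $\tilde\phi\tilde D$ lie within distance $\frac15$ of the points $(\pm1,\pm1)$, and both transforms are nonnegative multiples of $-i\operatorname{sgn}k_2$. By \eqref{planch}, the formula holds with a nonzero measure $\mathfrak p\geq0$, which we normalize by the choice of $c$.
\end{proof}

\section{The initial data and the interaction of the waves}\label{sec3}

Fix $0<\gamma\leq10^{-4}$ with $35\gamma<\min\{\frac2p-\frac12,\frac12-r\}$, and set
\begin{gather*}
s=1-60\gamma,\qquad\iota=\gamma^2/10,\qquad\sigma_A=\tfrac12+29\gamma+\iota,\qquad\sigma_w=s+\gamma+\iota,\\
\la_n=2^{\lfloor(1+4\gamma)^n\rfloor},\qquad j_n=2^{10n^2},\qquad J_n=2j_{n+1}+j_n,\qquad e_n(z)=\sin2j_nz .
\end{gather*}
Let $\mathcal D_n$ be the set of powers of $2$ in $[\la_n,\la_{n+1})$, and let $d_n$ be its cardinality. The index $n$ always satisfies $n\geq n_0$, where $n_0$ is large and is chosen last. The symbol $o(1)$ refers to $n_0\to\infty$ with $T$ fixed, and is uniform in all other variables. Thus $\la_{n+1}\asymp\la_n^{1+4\gamma}$ and $j_{n+1}=\la_n^{o(1)}$. We write
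$$
f\prec\sigma\quad\mbox{if}\quad\|f\|_{\sigma'}=o(1)\mbox{ for every }\sigma'>\sigma,
$$
and $f\prec^*\sigma$ if the same holds for the starred norms. Define
$$
\rho_n=\la_n^{4-s}[\tilde P]_{\la_n}+\frac1{d_n}\sum_{\mu\in\mathcal D_n}\mu^{4-s}[\tilde D]_\mu .
$$

The \emph{waves} are the solutions $\Pi_\alpha=\pi_\alpha(t,x)\cos m_\alpha z$ of the heat equation listed below, for $n\geq n_0$ and $\mu\in\mathcal D_n$:
$$
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|c|c}
\mbox{type}&m_\alpha&e^{m_\alpha^2t}\pi_\alpha&\sigma_\alpha\\ \hline
P&\la_n&\la_n^{s+\gamma-7/2}\rho_{n+1}&\frac12+26\gamma\\
Q&\la_n+J_n&-2j_n\la_n^{1/2}[\tilde Q]_{\la_n}&\frac12\\
S&3\la_n&(8j_n)^{1/2}\la_n^{1/2+29\gamma}[\tilde S]_{\la_n}&\frac12+29\gamma\\
\psi&5\mu&\mu^{s/2}[\tilde\psi]_\mu&s/2\\
D&5\mu+2j_n&2j_n\mu^{s/2}[\tilde D]_\mu&s/2
\end{array}
$$
The waves $P$ and $Q$ form the amplifier, $S$ squares the signal, and $\psi$ and $D$ produce the constant in \eqref{rec}. The last column records the bound
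\begin{equation}\label{amp}
\|\pi_\alpha\|_\sigma\leq m_\alpha^{\sigma_\alpha-\sigma+o(1)},\qquad\sigma\geq0.
\end{equation}
For type $P$, this holds because $s+\gamma-\frac72+(4-s)(1+4\gamma)^2\leq\frac12+26\gamma$.

We call $P$ and $Q$ with the same $n$ \emph{partners}, and likewise $\psi$ and $D$ with the same $\mu$. Distinct waves that are not partners satisfy
\begin{equation}\label{gap}
|m_\alpha-m_\beta|\geq\tfrac1{10}\max\{m_\alpha,m_\beta\}.
\end{equation}
In particular, each dyadic interval contains a bounded number of the $m_\alpha$. Hence $\Pi:=\sum_\alpha\Pi_\alpha\prec\frac12+29\gamma$.

With $u^*=(v^*,w^*)$, the initial datum is
\begin{equation}\label{datum}
v_0=v^*+(\Pi|_{t=0},0),\qquad w_0=w^*-\I\partial_1\Pi|_{t=0}.
\end{equation}
The horizontal scales $1/\mu$ in $\Pi_\alpha$ satisfy $cm_\alpha\leq\mu\leq m_\alpha^{1+9\gamma}$, with $\mu\asymp m_\alpha$ except for type $P$. So the contribution of $\Pi_\alpha$ to $u_0$ has amplitude at most $m_\alpha^{1/2+35\gamma+o(1)}$. Its norms in $L^p$ and $H^r$ are smaller than this by the factors $m_\alpha^{-2/p}$ and $m_\alpha^{r-1}$. Therefore $u_0$ is admissible, and
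\begin{gather}
\|u_0-u^*\|_{L^p}+\|u_0-u^*\|_{H^r}=o(1),\label{close}\\
e^{t\Delta}(w_0-w^*)\prec0.51,\qquad e^{t\Delta}(w_0-w^*)\prec^*0.76 .\label{w0}
\end{gather}

Next we define the operators that describe one stage:
\begin{gather*}
(\ell_nf)(z)=\int_0^T\!\!\int_{\mathbb T^2}\rho_nf\,dxdt,\qquad Z_ny=2j_n\I(y\sin J_nz),\qquad\Phi_n(y)=8j_n\I\big((Z_ny)^2\big),\\
W_n[y]=\la_n^{s+\gamma}[\omega]_{\la_n}Z_ny,\qquad\LL f=\sum_nW_n[\ell_{n+1}f].
\end{gather*}
The coefficients of $[\tilde P]_\mu$ and $[\tilde D]_\mu$ are bounded by $C\mu^{-2}e^{-c\mu^2t}$. Thus, for $0\leq\sigma<2$,
\begin{equation}\label{read}
\Big\|\mu^{4-s}\int_0^T\!\!\int[\tilde P]_\mu f\,dxdt\Big\|\leq C\mu^{\sigma-s}\|f\|_\sigma,\qquad\|W_n[y]\|^*_\sigma\leq\la_n^{s+\gamma-\sigma+o(1)}\|y\|,
\end{equation}
and the first bound also holds for $D$. It follows that $\LL$ is bounded from $Y^1$ to $Y^{1.1}$ and from $Y^{s+\iota}$ to $Y^1$, and that
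\begin{equation}\label{Lgain}
\|\ell_nf\|\leq C\la_n^{-\gamma/2}\|f\|_{s-\gamma/2},\qquad\|\LL f\|^*_{s+\gamma/2-\gamma^2}\leq o(1)\|f\|_{s-\gamma/2}.
\end{equation}
The gain $\gamma^2$ comes from $\la_{n+1}^{-\gamma/2}\asymp\la_n^{-\gamma/2-2\gamma^2}$. Since $\rho_n$ is even in $x_1$ and $\omega$ is odd in $x_1$, we also have
\begin{equation}\label{nil}
\ell_nM_\e\LL=0,\qquad\LL M_\e\LL=0 .
\end{equation}

The next lemma shows that $Q$ sees its partner only as a distant point source.

\begin{lemma}\label{source}
Let $\la=\la_n$, $\rho=\rho_{n+1}$, $\|w\|_{\sigma_w}\leq1$ and $0\leq\sigma<2$. Then
\begin{gather}
\|\rho[\tilde Q]_\la\|_0+\|\rho\,\G_0(w[\tilde Q]_\la)\|_0=O(\la^{-\infty}),\label{src1}\\
\big\|[e^{-2t}\tilde Q]_\la\,\G_0(w\rho)-\la^2[f_Q]_\la\,\ell_{n+1}w\big\|_\sigma\leq C\la^{2-5\gamma/2-\sigma}.\label{src2}
\end{gather}
\end{lemma}

\begin{proof}
By linearity we may take $w=h(t)e^{i(k\cdot x+jz)}$ with $|h|\leq t^{-\sigma_w/2}$, provided the bounds are uniform in $(k,j)$. Put $t_*=\la^{-2-\gamma/4}$.

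Consider first $t\leq t_*$. Together with all their derivatives, $[\tilde Q]_\la$ is $O(\la^{-\infty})$ on $\{|x|\leq3/(4\la)\}$, and $\rho$ is $O(\la^{-\infty})$ outside $\{|x|\leq1/(4\la)\}$. For $\tau\leq t_*$, the mass of $\Gamma(\tau,\cdot)$ outside $\{|x|\leq1/(2\la)\}$ is $O(\la^{-\infty})$. Now
$$
e^{-ik\cdot x}e^{\tau\Delta_H}(e^{ik\cdot x}f)=\int_{\mathbb R^2}\Gamma(\tau,x')e^{-ik\cdot x'}f(x-x')\,dx'.
$$
Take for $f$ one of the functions $\rho$, $[\tilde Q]_\la$, and multiply by the other, both at times at most $t_*$. The product is $O(\la^{-\infty})$ in $C^3(\mathbb T^2)$, uniformly in $k$. Its coefficients are therefore $O(\la^{-\infty})(1+|k'|)^{-3}$. This handles \eqref{src1} and the first term of \eqref{src2}. The second term of \eqref{src2} is $O(\la^{-\infty})$ too, since $f_Q$ vanishes to infinite order at $t=0$.

Now let $t\geq t_*$. The spectrum of $\rho$ lies in $\{|k|\geq c\la_{n+1}\}$, so $\rho$ is $O(\la^{-\infty})$ for all times after $t_*/2$. This proves \eqref{src1}. It also lets us restrict the time integrals in $\G_0(w\rho)$ and $\ell_{n+1}w$ to $(0,t_*/2)$. The coefficient of $\G_0(w\rho)-\la^2[\Gamma]_\la\ell_{n+1}w$ at $(k',j)$ is then
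$$
\int_0^{t_*/2}\Big(e^{-(t-t')|k'|^2}\hat\rho(t',k'-k)-e^{-t|k'|^2}\hat\rho(t',-k)\Big)h(t')\,dt'.
$$
The coefficients of the part of $\rho$ at scale $\mu$ are bounded by $C\mu^{2-s}e^{-c\mu^2t'}$, and their Lipschitz constant in $k$ is smaller by a factor $\mu^{-1}$. So this part contributes at most
$$
C\mu^{\sigma_w-s}\big(|k'|/\mu+|k'|^2/\mu^2\big)e^{-t_*|k'|^2/2}.
$$
Since $\mu\geq\la_{n+1}$, the sum over $k'$ is at most $C\mu^{\gamma+\iota-1}t_*^{-3/2}\leq C\la^{2-5\gamma/2}$. We multiply by $[e^{-2t}\tilde Q]_\la$ and use Lemma \ref{per}. Its proof also shows that $[e^{-2t}\tilde Q]_\la[\Gamma]_\la=[f_Q]_\la+O(\la^{-\infty})$ for $t\geq t_*$. This gives \eqref{src2}.
\end{proof}

A vertical velocity $w$ acts on the waves through $\HH_wf=-\G\partial_z(wf)$. By Lemma \ref{heat},
\begin{equation}\label{H}
\|\HH_wf\|_{\sigma+\sigma'-1}\leq C\|w\|_{\sigma'}\|f\|_\sigma,\qquad\sigma+\sigma'<2 .
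\end{equation}
If $\|w\|_1$ is small, the series $A=\sum_{i\geq0}\HH_w^i\Pi$ converges in $X^{\sigma_A}$ and solves $\partial_tA-\Delta A+\partial_z(wA)=0$. We expand
$$
\K(A^2)=\sum_{i\geq0}B_i(w),\qquad B_i(w)=\sum_{l=0}^i\K\big(\HH_w^l\Pi\cdot\HH_w^{i-l}\Pi\big),
$$
and compute the first three terms.

\begin{proposition}[Orders zero and one]\label{order01}
Let $q^\flat=\sum_n\sum_{\mu\in\mathcal D_n}\mu^s[E]_\mu e_n$. Then, uniformly for $\|w\|^*_{\sigma_w}\leq1$,
$$
B_0-q^\flat\prec^*s-\gamma,\qquad B_1(w)-\LL w\prec^*s-\gamma .
$$
\end{proposition}

\begin{proof}
Put $\pi_\beta'=m_\beta\G_{m_\beta}(w\pi_\beta)$. By Lemma \ref{heat}(iii), $\HH_w\Pi-\sum_\beta\pi'_\beta\sin m_\beta z\prec0.26$. Hence, up to an error $\prec^*0.77$ in $B_1$,
\begin{align*}
B_0&=\frac12\sum_{\alpha,\beta,\pm}\K\big(\pi_\alpha\pi_\beta\cos(m_\beta\pm m_\alpha)z\big),\\
B_1(w)&=\sum_{\alpha,\beta,\pm}\K\big(\pi_\alpha\pi'_\beta\sin(m_\beta\pm m_\alpha)z\big).
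\end{align*}
The terms with $\alpha=\beta$ and the minus sign vanish. Consider the terms with the plus sign, and those from distinct waves that are not partners. By \eqref{gap}, Lemma \ref{heat}(iv) and \eqref{amp}, their total norm in $Y^{0.76}$ is at most
$$
C\sum_{\alpha,\beta}(m_\alpha m_\beta)^{-1/8}\|\pi_\alpha\|_{0.38}\|\pi_\beta\|_{0.38}=o(1).
$$
There remain the partners, with the minus sign. In their main terms we may replace $m_\alpha$ by $\la_n$ or $5\mu$ in the factor $e^{-m_\alpha^2t}$. Indeed, this changes $\pi_\alpha$ by a function that obeys \eqref{amp} with $\sigma_\alpha-1$, so the error is $\prec^*0.51$.

By Lemma \ref{per}, the pair $(\psi,D)$ contributes $\mu^s[E]_\mu e_n+O(\mu^{-\infty})$ to $B_0$. The contribution of all these pairs to $B_1$ is $\prec^*s+\sigma_w-1$, by \eqref{amp}.

By \eqref{src1}, the pair $(P,Q)$ contributes $O(\la_n^{-\infty})$, except for the term of $B_1$ with $\alpha$ of type $Q$ and $\beta$ of type $P$. That term is
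$$
2j_n\la_n^{s+\gamma-2}\,\K\big([e^{-2t}\tilde Q]_{\la_n}\G_0(w\rho_{n+1})\sin J_nz\big).
$$
By \eqref{src2}, it differs from $W_n[\ell_{n+1}w]$ by at most $\la_n^{s-3\gamma/2-\sigma+o(1)}$ in $Y^\sigma$. Summing over $n$ completes the proof.
\end{proof}

Let $\mathcal Y_n$ be the set of real odd functions $y(z)$ with frequencies in $j_n\mathbb Z$ and $\|y\|\leq2$. For a sequence $\yy=(y_n)$ with $y_n\in\mathcal Y_n$, put
$$
\bar w=\sum_nW_n[y_{n+1}],\qquad q^\sharp=\sum_n\la_n^s[F]_{\la_n}\Phi_n(y_{n+1}).
$$
By Lemma \ref{per}, we have $\bar w\prec^*s+\gamma$ and $q^\flat,q^\sharp\prec^*s$.

\begin{proposition}[Order two]\label{order2}
We have $B_2(\bar w)-q^\sharp\prec^*s-2\gamma/3$.
\end{proposition}

\begin{proof}
The expression $B_2(\bar w)$ is multilinear in two copies of $\Pi$ and two copies of $\bar w$. By \eqref{H}, if the factors lie in $X^{\sigma_1},\dots,X^{\sigma_4}$, it lies in $Y^{\sigma_1+\dots+\sigma_4-2}$. All the products that occur below have exponents less than $2$, as Lemma \ref{heat} requires. The natural exponents are $\frac12+29\gamma$ for a wave $S$ and $s+\gamma$ for $W_n$, and they give the total $s$. So the terms containing a wave of another type are $\prec^*s-3\gamma$.

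Consider a term with two waves $S$, in which the four indices are not all equal. Let $n$ be the largest index and $n'<n$ the smallest. Raise the exponent of one factor with index $n$ by $\frac14$, lower that of one factor with index $n'$ by $\frac14+\frac{3\gamma}4$, and raise the other two by $\iota$. By \eqref{amp} and \eqref{read}, the norm of the term in $Y^{s-3\gamma/4+2\iota}$ is at most
$$
\la_n^{-1/4+o(1)}\la_{n-1}^{1/4+3\gamma/4}\leq\la_n^{-\gamma/5}.
$$
There are $O(n^3)$ such terms for each $n$, so their sum is $\prec^*s-2\gamma/3$.

Finally, let all four indices equal $n$. Let $m=3\la_n$, let $\pi^{(0)}\cos mz$ be the wave $S$, and put $W=W_n[y_{n+1}]$ and $\pi^{(i)}=m\G_m(W\pi^{(i-1)})$. By Lemma \ref{heat}(iii), we may replace the first and second iterates of $\HH_W$ on this wave by $\pi^{(1)}\sin mz$ and $-\pi^{(2)}\cos mz$. By Lemma \ref{heat}(iv), we may then drop the terms containing $\cos2mz$. Summed over $n$, these errors are $\prec^*0.77$. What is left is $\K\big(\frac12(\pi^{(1)})^2-\pi^{(0)}\pi^{(2)}\big)$. By Lemma \ref{per},
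$$
\pi^{(i)}=(8j_n)^{1/2}\la_n^{1/2+29\gamma-59\gamma i}[a_i]_{\la_n}(Z_ny_{n+1})^i+O(\la_n^{-\infty}).
$$
So this remaining term equals $\la_n^s[F]_{\la_n}\Phi_n(y_{n+1})+O(\la_n^{-\infty})$.
\end{proof}

We can now give the precise form of \eqref{rec}. With $g$ from Lemma \ref{profiles}, let
$$
g_n(\e)=\frac1{d_n}\sum_{\mu\in\mathcal D_n}g\Big(\frac{\e\mu}{2j_n}\Big).
$$
A pair $(\e,\yy)$, with $0\leq\e\leq1$ and $y_n\in\mathcal Y_n$, is called \emph{compatible} if, for all $n$,
\begin{equation}\label{comp}
\|y_n-g_n(\e)e_n-\Phi_n(y_{n+1})\|\leq\la_n^{-\gamma},\qquad\e\la_n\|y_{n+1}\|\leq\la_n^{-\gamma}.
\end{equation}
We give the set of compatible pairs the topology of convergence of $\e$ and of each $y_n$.

\begin{proposition}[Approximate solution]\label{approx}
Let $(\e,\yy)$ be compatible, and let $\bar q=M_\e q^\flat+q^\sharp$. Then
\begin{gather}
\|\ell_n\bar q-y_n\|\leq C\la_n^{-\gamma},\label{ap1}\\
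M_\e\LL\bar q-\bar w\prec^*s,\qquad M_\e\big(B_0+B_2(\bar w)\big)-\bar q\prec^*s-2\gamma/3 .\label{ap2}
\end{gather}
\end{proposition}

\begin{proof}
By parity in $x_2$, the $P$ part of $\rho_n$ annihilates $M_\e q^\flat$, and the $D$ part annihilates $q^\sharp$. The spectra of $[\tilde D]_\mu$ and $[E]_{\mu'}$ are disjoint for $\mu\neq\mu'$. Moreover,
$$
M_\e([E]_\mu e_n)=[(1-\kappa^2\Delta_H)^{-1}E]_\mu e_n,\qquad\kappa=\e\mu/(2j_n),
$$
and the seminorms of this profile are bounded uniformly in $\kappa$. Lemmas \ref{per} and \ref{profiles} give $\ell_nM_\e q^\flat=g_n(\e)e_n+O(\la_n^{-\infty})$. They also show that the $n$-th term of $q^\sharp$ contributes $\Phi_n(y_{n+1})+O(\la_n^{-\infty})$. By \eqref{read} with $\sigma=s\pm\frac12$, the term with index $n'\neq n$ contributes at most $C\min\{\la_n/\la_{n'},\la_{n'}/\la_n\}^{1/2}$; here we used that $\Phi_{n'}$ is bounded on $\mathcal Y_{n'+1}$, uniformly in $n'$ (see Lemma \ref{cheb}). The sum of these contributions is at most $\la_n^{-\gamma}$. With \eqref{comp}, this proves \eqref{ap1}.

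By \eqref{ap1} and \eqref{read}, $\LL\bar q-\bar w\prec^*s$. For $j\neq0$, the symbol of $M_\e-1$ is bounded by $\e|k|$. So the second condition in \eqref{comp} gives $(M_\e-1)\bar w\prec^*s$ and $(M_\e-1)q^\sharp\prec^*s-\gamma$. Now \eqref{ap2} follows from Propositions \ref{order01} and \ref{order2}.
\end{proof}

\section{Estimates uniform in the aspect ratio}\label{sec4}

We first write \eqref{SNS} in a form that is regular at $\e=0$. Let $U=(v,\e w)$. Let $\mathbf n$ be the unit vector along $(\e k,j)$ if $j\neq0$, and along $(k,0)$ if $j=0$. Let $\mathbb P_\e$ be the multiplier with symbol $\mathrm{Id}-\mathbf n\otimes\mathbf n$. For divergence free $u$, the system \eqref{SNS} reads
\begin{equation}\label{proj}
\partial_tU-\Delta U+\mathbb P_\e\dv(u\otimes U)=0,\qquad\hat p=-\mathbf n\cdot\widehat{U\otimes U}\,\mathbf n .
\end{equation}
Inserting this pressure in the momentum equations, we find, for $\e>0$,
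\begin{align}
v&=e^{t\Delta}v_0-\G\big[\partial_z(wv)+\dv_H(v\otimes v)+\nabla_Hp\big],\label{eqv}\\
w&=e^{t\Delta}w_0+\G\big[\mathcal T_\e(v\otimes v)+\mathcal C_\e(wU)\big].\label{eqw}
\end{align}
Here $\mathcal T_\e=M_\e\I\dv_H\dv_H$, and $\mathcal C_\e$ vanishes at $j=0$ and is otherwise given by
$$
\widehat{\mathcal C_\e f}=i\,\frac{(j^2-\e^2|k|^2)\,k\cdot\hat f_H-\e j|k|^2\hat f_3}{j^2+\e^2|k|^2}.
$$
The symbols of $\e\mathcal T_\e$ and $\mathcal C_\e$ are bounded by $C|k|$. Conversely, for every $\e\in[0,1]$, the nonlinear terms of \eqref{eqv}--\eqref{eqw} cancel in $k\cdot\hat v+j\hat w$. So a solution of \eqref{eqv}--\eqref{eqw} is divergence free and solves \eqref{proj}, also when $\e=0$.

\begin{proposition}[Local solution]\label{fixed}
There is $T\in(0,1]$ such that the following holds for all large $n_0$. For each compatible pair $(\e,\yy)$, the system \eqref{eqv}--\eqref{eqw} has a solution $u[\e,\yy]=(v,w)$ on $(0,T]$ with
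\begin{equation}\label{bounds}
\|(v,\e w)\|_{0.55}+\|w\|_{\sigma_w}\leq1,\qquad\|\ell_nw-y_n\|\leq C\la_n^{-\gamma/2}.
\end{equation}
The map $(\e,\yy)\mapsto v\in X^{0.55}$ is continuous.
\end{proposition}

\begin{proof}
The unknowns are real functions
$$
(q,V,\varphi)\in\mathcal E:=Y^{s-\gamma/2}\times X^{1/4}\times X^{0.55},
$$
where $q$ and $\varphi$ are odd in $z$, and $V=(V_1,V_2)$ is even. We take them in the ball of a small radius $\delta_0$, and define
$$
w=(1+M_\e\LL)(\bar q+q),\qquad A=\sum_{i\geq0}\HH_w^i\Pi,\qquad v=(A,0)+V,\qquad U=(v,\varphi).
$$
By \eqref{Lgain} and \eqref{ap2},
\begin{equation}\label{wbd}
\|w-\bar w\|^*_{s+\gamma/2-\gamma^2}+\|w\|^*_{\sigma_w}\leq4\delta_0+o(1),\qquad\|A\|_{\sigma_A}=o(1).
\end{equation}
Define $p$ by \eqref{proj}, and let $\mathcal N$ be the right-hand side of \eqref{eqw}. We solve
\begin{align}
q&=\mathcal N-M_\e\LL w-\bar q,\label{f1}\\
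V&=e^{t\Delta}v^*-\G\big[\partial_z(wV)+\dv_H(v\otimes v)+\nabla_Hp\big],\label{f2}\\
\varphi&=\e e^{t\Delta}w_0+\G\big[\e\mathcal T_\e(v\otimes v)+\mathcal C_\e(\varphi U)\big].\label{f3}
\end{align}
By \eqref{nil}, $w=\bar q+q+M_\e\LL w$, so \eqref{f1} is equivalent to \eqref{eqw}. Likewise, \eqref{f2} is equivalent to \eqref{eqv}. Let $\Psi$ be the map given by the right-hand sides. Let $\mathcal E'$ be $\mathcal E$ with all three exponents lowered by $\iota$. We claim that, on the ball,
\begin{equation}\label{contr}
\|\Psi\|_{\mathcal E'}\leq C(\delta_0^2+T^{1/10})+o(1),\qquad\operatorname{Lip}_{\mathcal E}\Psi\leq C\delta_0+o(1),
\end{equation}
where $C$ is independent of $T$, $\delta_0$, $n_0$ and $(\e,\yy)$.

In each equation, the data contribute at most $CT^{1/10}+o(1)$, by \eqref{w0} and the smoothness of $u^*$. In \eqref{f2}--\eqref{f3}, the term $\G\partial_z(wV)$ lies in $X^{\sigma_w-3/4}\subset X^{1/4-\iota}$. The other nonlinear terms there consist of $\G$ and a symbol of size $|k|$ acting on $U\otimes U\in X^{1.1}$, so they lie in $X^{0.1}$.

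The right-hand side of \eqref{f1} equals
\begin{align*}
&\big[M_\e(B_0+B_2(\bar w))-\bar q\big]+M_\e\big[B_1(w)-\LL w\big]+M_\e\big[B_2(w)-B_2(\bar w)\big]\\
&\qquad+M_\e\sum_{i\geq3}B_i(w)+\big[\mathcal N-M_\e\K(A^2)\big].
\end{align*}
The first two terms are $o(1)$ in $Y^{s-\gamma/2-\iota}$, by Propositions \ref{approx} and \ref{order01}. By \eqref{H} and \eqref{wbd}, the third is $o(1)$ in the space with exponent
$$
2\sigma_A+\sigma_w+(s+\gamma/2-\gamma^2)-2=s-\gamma/2-7\iota .
$$
The fourth is $o(1)$ in the space with exponent $2\sigma_A+3(\sigma_w-1)<s-\gamma$. Apart from $e^{t\Delta}w_0$, the fifth is
$$
M_\e(\partial_1^2\G\I-\K)(A^2)+\G\mathcal T_\e\big(v\otimes v-(A,0)\otimes(A,0)\big)+\G\mathcal C_\e(wU).
$$
These three terms lie in $Y^{0.8}$. For the first we use Lemma \ref{heat}(v). For the second, the tensor lies in $X^{0.8}$. For the third, $wU\in X^{1.55}$, and we use Lemma \ref{heat}(ii) with $\kappa=5/4$.

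Every term above that depends on the unknowns either has a coefficient $o(1)$, or is at least quadratic in $(w,V,\varphi)$. The estimates are multilinear, and $q\mapsto w$ is affine, with a bounded linear part in the norms of \eqref{wbd}. So they apply to differences as well, and \eqref{contr} follows. Choosing $\delta_0$, then $T$, and then $n_0$, we obtain a contraction of the ball with constant $\frac12$.

At the fixed point, $d=\varphi-\e w$ satisfies $d=\G\mathcal C_\e(dU)$. Hence $\|d\|_1\leq C\|U\|_{0.55}\|d\|_1$, and so $d=0$. Thus \eqref{eqv}--\eqref{eqw} hold with $U=(v,\e w)$. By \eqref{nil}, $\ell_nw=\ell_n\bar q+\ell_nq$. So \eqref{bounds} follows from \eqref{wbd}, \eqref{ap1} and \eqref{Lgain}.

For the continuity, let $(\e^i,\yy^i)\to(\e,\yy)$, and let $\mathbf z^i$ and $\mathbf z$ be the fixed points of the corresponding maps $\Psi^i$ and $\Psi$. The series for $\bar q$ converges uniformly in $Y^{s+\iota}$, and all the symbols above are continuous in $\e\in[0,1]$ for each $\xi$. By dominated convergence, $\bar q^i\to\bar q$ in $Y^{s+\iota}$, and $\Psi^i(\mathbf z)\to\Psi(\mathbf z)$ in $Y^{1.1}\times X^{1/4}\times X^{0.55}$. The latter sequence is bounded in $\mathcal E'$, so by log-convexity it converges in $\mathcal E$. Since $\|\mathbf z^i-\mathbf z\|_{\mathcal E}\leq2\|\Psi^i(\mathbf z)-\Psi(\mathbf z)\|_{\mathcal E}$, we get $w^i\to w$ in $Y^1$ and $v^i\to v$ in $X^{0.55}$.
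\end{proof}

From now on $T$ and $n_0$ are fixed, with $n_0$ as large as the arguments require, and constants may depend on them.

\begin{proposition}[Global solution]\label{global}
There is $\e_0\in(0,1/\la_{n_0})$ such that, for compatible pairs with $0\leq\e<\e_0$, the solution $u[\e,\yy]$ extends to a global Leray-Hopf solution with datum $u_0$. It is smooth for $t>0$ and satisfies the energy equality. If $\e>0$, it is the only Leray-Hopf solution with this datum. The map $(\e,\yy)\mapsto v[\e,\yy]\in\mathcal X$ is continuous and has relatively compact range.
\end{proposition}

\begin{proof}
By \eqref{bounds}, $\|u(t)\|_{L^\infty}\leq Ct^{-1/2+25\gamma}$. Since $\mathbb P_\e$ is an orthogonal projection, \eqref{proj} gives
$$
\|U(t)-e^{t\Delta}U(0)\|_{L^2}\leq C\int_0^t(t-t')^{-1/2}t'^{-1/2+25\gamma}\|U(t')\|_{L^2}\,dt'.
$$
We start from $\|U(t)\|_{L^2}\leq Ct^{-0.275}$ and apply this finitely many times. The result is
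\begin{equation}\label{trace}
\|U(t)-e^{t\Delta}U(0)\|_{L^2}\leq Ct^{25\gamma},\qquad0<t\leq T.
\end{equation}
Thus $u\otimes U\in L^2((0,T)\times\Omega)$. By the theory of the heat equation, $U\in C([0,T];L^2)\cap L^2(0,T;H^1)$, and the energy equality holds. Testing \eqref{proj} with $-\Delta U$ gives
$$
\frac d{dt}\|\nabla U\|_{L^2}^2+\|\Delta U\|_{L^2}^2\leq\|u\|_{L^\infty}^2\|\nabla U\|_{L^2}^2 .
$$
So, for every $t_0>0$, $U$ is bounded in $L^\infty(t_0,T;H^1)\cap L^2(t_0,T;H^2)$, uniformly in $(\e,\yy)$. In particular, $\|v\|_{H^2}\leq B$ at some time in $[T/2,T]$, with $B$ uniform. We apply Lemma \ref{known} from that time. This gives $\e_0$, the global extension, and the same uniform bounds on $(t_0,\infty)$.

Let $\e>0$. We have $U\in L^2(0,\infty;L^\infty)$, so Serrin's weak-strong argument \cite{SERRIN} applies. If $U'$ is the difference between another Leray-Hopf solution and $U$, it gives
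$$
\|U'(t)\|_{L^2}^2+2\int_0^t\|\nabla U'\|_{L^2}^2\,dt'\leq\frac2\e\int_0^t\|U\|_{L^\infty}\|U'\|_{L^2}\|\nabla U'\|_{L^2}\,dt'.
$$
The Young and Gronwall inequalities give $U'=0$.

For $t\geq t_0$, $v$ is uniformly bounded in $H^1$, and $\partial_tv$ in $H^{-3}$. Moreover, $\|U(t)\|_{L^2}\leq e^{-t}\|u_0\|_{L^2}$, by the Poincar\'e inequality. With \eqref{trace} and the Arzel\`a-Ascoli theorem, this gives the relative compactness in $\mathcal X$. Finally, let $(\e^i,\yy^i)\to(\e,\yy)$. By the uniform bounds, any limit point of $v[\e^i,\yy^i]$ is, for $t>0$, a strong solution of \eqref{SNS} with parameter $\e$. It equals $v[\e,\yy]$ on $(0,T]$ by Proposition \ref{fixed}, and afterwards by the uniqueness of strong solutions.
\end{proof}

\section{The hydrostatic limit I: the set of limit points}\label{sec5}

It remains to find compatible pairs. We index the points of $K$ by $n\geq n_0$, and put $\theta_n=2^{-20n}$.

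\begin{lemma}\label{cheb}
For $y,y'\in\mathcal Y_{n+1}$, the function $\Phi_n(y)$ is odd, has frequencies in $j_n\mathbb Z$, and satisfies
\begin{equation}\label{lip}
\|\Phi_n(y)-\Phi_n(y')\|\leq128\|y-y'\|.
\end{equation}
If $|b|\leq1$ and $\|y-be_{n+1}\|\leq\theta_{n+1}$, then
\begin{equation}\label{step}
\|\Phi_n(y)+2b^2e_n\|\leq\theta_n/2 .
\end{equation}
\end{lemma}

\begin{proof}
On functions with frequencies in $j_n\mathbb Z$, the operator $j_n\I$ has norm at most $1$. So $\|Z_ny\|\leq2\|y\|$, and \eqref{lip} follows. Next,
$$
Z_ne_{n+1}=\sin j_nz-\frac{j_n}{4j_{n+1}+j_n}\sin(4j_{n+1}+j_n)z,\qquad8j_n\I(\sin^2j_nz)=-2e_n .
$$
Hence $\|\Phi_n(be_{n+1})+2b^2e_n\|\leq6j_n/j_{n+1}\leq\theta_n/4$. With \eqref{lip}, this gives \eqref{step}.
\end{proof}

\begin{proposition}\label{limits}
There is a continuous map $\bb\mapsto\yy(\bb)$ on $K$ such that $(0,\yy(\bb))$ is compatible and $\|y_n(\bb)-b_ne_n\|\leq\theta_n$. The map $\bb\mapsto v^{\bb}:=v[0,\yy(\bb)]\in\mathcal X$ is continuous and injective.
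\end{proposition}

\begin{proof}
Put $y_N^N=b_Ne_N$, and $y_n^N=e_n+\Phi_n(y^N_{n+1})$ for $n<N$. By \eqref{step} and downward induction, $\|y_n^N-b_ne_n\|\leq\theta_n$. By \eqref{lip}, $\|y_n^{N+1}-y_n^N\|\leq128^{N-n}\theta_N$. So $y_n^N$ converges as $N\to\infty$, uniformly on $K$. The limit satisfies $y_n=e_n+\Phi_n(y_{n+1})$, and $g_n(0)=1$. This proves the first statement, and Proposition \ref{global} gives the continuity of $v^{\bb}$.

If $v^{\bb}=v^{\bb'}$, then the vertical velocities agree. By \eqref{bounds}, $|b_N-b_N'|\leq2\theta_N+C\la_N^{-\gamma/2}$. Therefore $|b_n-b_n'|\leq4^{N-n}|b_N-b'_N|\to0$ as $N\to\infty$.
\end{proof}

For $0<\e<\e_0$, define $N=N(\e)$ by $\la_N\leq1/\e<\la_{N+1}$. We have $g(\kappa)\leq\min\{1,1/\kappa\}$ and $1-g(\kappa)\leq3\kappa^2$. Hence
\begin{equation}\label{gn}
g_n(\e)\leq\frac{2j_n}{\e\la_n},\qquad1-g_n(\e)\leq\Big(\frac{\e\la_{n+1}}{j_n}\Big)^2,\qquad g_n(\e)\leq\frac{Cn^2}{d_n}\ \mbox{ if }\e\la_n\geq1,
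\end{equation}
where $C$ is absolute. Since $d_n\asymp(1+4\gamma)^n$, the number $g_{N+1}(\e)$ is small, and it tends to zero with $\e$. In particular,
\begin{equation}\label{bN}
b_N(\e):=g_N(\e)-2g_{N+1}(\e)^2\in[-\tfrac12,1).
\end{equation}
We complete it to a point $\bb(\e)\in K$, taking $b_n\geq0$ for $n>N$.

\begin{proposition}\label{shadow}
For $0<\e<\e_0$ there is a compatible pair $(\e,\yy^\e)$. The solution $v_\e=v[\e,\yy^\e]$ is piecewise continuous in $\e$, and
$$
\lim_{\e\to0}\|v_\e-v^{\bb(\e)}\|_{\mathcal X}=0 .
$$
\end{proposition}

\begin{proof}
Put $y^\e_n=0$ for $n\geq N+2$, and $y^\e_n=g_n(\e)e_n+\Phi_n(y^\e_{n+1})$ for $n\leq N+1$. By \eqref{gn}, $1-g_n(\e)\leq\theta_N$ for all $n<N$. So \eqref{step} gives $\|y^\e_n-b_n(\e)e_n\|\leq\theta_n$ for $n\leq N$, and $y_n^\e\in\mathcal Y_n$ for all $n$.

The first condition in \eqref{comp} needs checking only for $n\geq N+2$, where $g_n\leq2j_n\la_{n-1}/\la_n\leq\la_n^{-\gamma}$. In the second condition, the left-hand side is at most $2\la_n/\la_{n+1}$ for $n<N$, at most $2j_{N+1}\la_N/\la_{N+1}$ for $n=N$, and zero for $n>N$. So the pair is compatible. It depends continuously on $\e$ as long as $N$ is constant.

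By \eqref{lip}, $\|y_n^\e-y_n(\bb(\e))\|\leq3\cdot128^{N-n}\theta_N$ for $n\leq N$. For each $n$, this tends to zero with $\e$. The conclusion follows from the compactness of $K$ and the continuity in Propositions \ref{global} and \ref{limits}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm1}}]
Take the datum \eqref{datum}. It is $\delta$-close to $u^*$ for large $n_0$, by \eqref{close}. Part (i) follows from Propositions \ref{global} and \ref{shadow}. By Propositions \ref{global}, \ref{limits} and \ref{shadow}, the solutions $v^{\bb}$ have the stated properties, and every limit point of $v_\e$ is one of them.

Conversely, fix $\bb\in K$ and $n$. On the interval where $N(\e)=N$, the function $b_N(\e)$ is continuous. By \eqref{gn}, it is close to $0$ at one end and to $1$ at the other. So its range contains $[\frac14,\frac34]$ for large $N$. If $b_N(\e)=-\cos\vartheta$, then
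\begin{equation}\label{angle}
b_n(\e)=-\cos(2^{N-n}\vartheta).
\end{equation}
Thus $b_n(\e)$ takes the value $b_n$ for arbitrarily small $\e$, and then the preceding coordinates of $\bb(\e)$ and $\bb$ agree too. As $n$ is arbitrary, $\bb$ is a limit point of $\bb(\e)$, and $v^{\bb}$ is a limit point of $v_\e$. Since there is more than one limit point, $v_\e$ has no limit in the sense of distributions.
\end{proof}

\section{The hydrostatic limit II: convergence in law}\label{sec6}

We show that $\bb(\e)$ becomes equidistributed on every interval of fixed length in $\log\e$.

\begin{proposition}\label{equi}
For every $f\in C(K)$ and $L>0$,
$$
\lim_{a\to\infty}\frac1L\int_a^{a+L}f\big(\bb(e^{-\tau})\big)\,d\tau=\int_Kf\,d\mathfrak m .
$$
\end{proposition}

\begin{proof}
Polynomials in a single coordinate $b_n$ are dense in $C(K)$, and the Chebyshev polynomials of positive degree have mean zero for the arcsine law. Write $b_N=-\cos\vartheta$, $0<\vartheta<\pi$, as a function of $\tau=\log(1/\e)$ in $I_N=[\log\la_N,\log\la_{N+1})$. For large $a$, the interval $[a,a+L]$ meets at most two of the $I_N$. By \eqref{angle}, it suffices to prove that, for fixed $n$ and $l\geq1$,
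\begin{equation}\label{osc}
\int_Ie^{il2^{N-n}\vartheta(\tau)}d\tau\to0\quad\mbox{as }N\to\infty,
\end{equation}
uniformly over intervals $I\subset I_N$ of length at most $L$.

Let $\chi(\tau)=(1+e^{-2\tau})^{-1}$, $\tau_n^-=\log(\la_n/2j_n)$ and $\tau_n^+=\log(\la_{n+1}/2j_n)$. As a function of $\tau$, $g_n=\chi*\nu_n$. Here $\nu_n$ is the law of $\log(\mu|k|/2j_n)$, where $\mu$ is uniform on $\mathcal D_n$ and $k$ is independent with law $\mathfrak p$. This measure gives mass $1/d_n$ to each of the $d_n$ consecutive intervals of length $\log2$ that make up $[\tau_n^-,\tau_n^+]$. We have $\chi'=2\chi(1-\chi)\asymp e^{-2|\tau|}$ and $\chi''=(-2+4(1-\chi))\chi'$. Therefore
\begin{gather}
g_n'\asymp d_n^{-1}e^{-2\operatorname{dist}(\tau,[\tau_n^-,\tau_n^+])},\qquad g_n'\leq2\min\{g_n,1-g_n\},\qquad|g_n''|\leq2g_n',\label{g1}\\
\frac{g_n''}{g_n'}\geq-2+c_0\ \mbox{ on }[\tau_n^-,\tau_n^+],\qquad\frac{g_n''}{g_n'}\leq-2+4e^{-2(\tau-\tau_n^+)},\label{g2}
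\end{gather}
with absolute constants.

By \eqref{bN}, $b_N'=h_1-h_2$, where $h_1=g_N'>0$ and $h_2=4g_{N+1}g_{N+1}'>0$. We have $I_N\subset[\tau_N^-,\tau_{N+1}^+]$ and $\tau_{N+1}^-<\tau_N^+$. So, on $I_N$, \eqref{g1} gives
\begin{equation}\label{h12}
c\,d_{N+1}^{-2}\leq h_1+h_2\leq4(1-b_N),\qquad|b_N''|\leq4(h_1+h_2).
\end{equation}

Next we show that $h_1$ and $h_2$ nearly cancel only on a short interval. Let $h=\log(h_2/h_1)$, and suppose that $|h(\tau)|\leq1$. Then $d_Nh_1\leq Cg_{N+1}$, which tends to zero as $N\to\infty$. By \eqref{g1}, $\tau-\tau_N^+$ must tend to infinity. In particular $\tau\in[\tau_{N+1}^-,\tau_{N+1}^+]$, and for large $N$ \eqref{g2} gives
$$
h'\geq\frac{g_{N+1}''}{g_{N+1}'}-\frac{g_N''}{g_N'}\geq\frac{c_0}2 .
$$
Thus $h$ can cross $[-1,1]$ only upwards, and with slope at least $c_0/2$. For $0<\eta<1$, the set $\{\tau\in I_N:|h|\leq\eta\}$ is therefore an interval of length at most $C\eta$.

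Outside this interval, $|b_N'|\geq c\eta(h_1+h_2)$. We have $\vartheta'=b_N'/(1-b_N^2)^{1/2}$ and $1+b_N\geq\frac12$. So \eqref{h12} gives there
$$
|\vartheta'|\geq c\eta\,d_{N+1}^{-2},\qquad\Big|\frac{\vartheta''}{\vartheta'}\Big|\leq\Big|\frac{b_N''}{b_N'}\Big|+\frac{|b_N'|}{1-b_N^2}\leq\frac C\eta .
$$
We integrate by parts on the at most two remaining subintervals of $I$. This bounds the integral in \eqref{osc} by
$$
C\eta+C(1+L)\,\eta^{-2}d_{N+1}^2\,2^{n-N}.
$$
Since $d_{N+1}\leq(1+4\gamma)^{N+2}$, the second term tends to zero as $N\to\infty$. Letting $\eta\to0$ proves \eqref{osc}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm2}}]
Let $f(\bb)=\Lambda(v^{\bb})$, which is continuous on $K$. By Proposition \ref{shadow} and the relative compactness in Proposition \ref{global}, $\Lambda(v_\e)-f(\bb(\e))\to0$ as $\e\to0$. Let $\varrho$ be the density of $\log(1/\zeta)$. Then $\mathbb E\,\Lambda(v_{\e\zeta})$ has the same limit as
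$$
\int_0^\infty f\big(\bb(\e e^{-\tau})\big)\varrho(\tau)\,d\tau .
$$
If $\varrho$ is a step function, this limit is $\int_Kf\,d\mathfrak m$, by Proposition \ref{equi}. The general case follows by approximating $\varrho$ in $L^1$. Finally, $\mathfrak m$ has no atoms and $\bb\mapsto v^{\bb}$ is injective, so the limit law has no atoms.
\end{proof}

\end{document}
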